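\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{defin}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\A}{\mathcal A}
\newcommand{\m}{\mathfrak m}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\one}{\mathbf 1}
\newcommand{\sn}[1]{[\![#1]\!]}
\newcommand{\eps}{\varepsilon}

\title[Dimension-free estimates for nonlocal equations]{Dimension-free H\"older estimates for nonlocal equations with space-dependent operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study elliptic and parabolic equations driven by nonlocal operators of order $2s$, whose even kernels depend on the point in an arbitrary way. Viscosity solutions are shown to satisfy H\"older estimates with exponent and constant independent of the dimension. The elliptic estimate is uniform as $s\to1$. It covers both the Caffarelli--Silvestre class and fractional laplacians with a variable domain of integration, and it yields a dimension-free $C^{1,\alpha}$ estimate for Isaacs equations. For uniformly elliptic equations of second order, the corresponding statement is false.
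\end{abstract}

\maketitle

\section{Introduction}

The regularity theory of nonlocal equations in nondivergence form rests on one estimate: solutions are H\"older continuous, however roughly the kernel depends on the point. The operators in question are
\begin{equation}\label{op}
u\mapsto p.v.\int_{\R^N}\big(u(x+z)-u(x)\big)\,a(x,z)K_s(z)\,dz,\qquad K_s(z)=\frac{\kappa_{N,s}}{|z|^{N+2s}},
\end{equation}
where $s\in(0,1)$ and $a(x,z)=a(x,-z)\in[0,1]$. We take $\kappa_{N,s}=(1-s)2^s\pi^{-N/2}\Gamma(N/2+s)$. Then $a\equiv1$ gives $-(-\Delta)^s$ up to the factor $\Gamma(2-s)/(2^ss)$, which does not involve $N$.

The case $a\ge q>0$ is the class of Caffarelli and Silvestre \cite{CS}. Characteristic functions arise from the operator of Buccheri and Stefanelli \cite{BS},
\begin{equation}\label{bs}
h(x)u(x)+\mathcal L_s(\Omega(x),u(x)),\qquad \mathcal L_s(\Omega(x),u(x))=p.v.\int_{\Omega(x)}\frac{u(x)-u(y)}{|x-y|^{N+2s}}\,dy,
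\end{equation}
where $\Omega(x)-x$ agrees near the origin with a symmetric set of density at least $q$. In \cite{BS} the H\"older estimate supplies the compactness needed to construct the first eigenfunction.

The known H\"older exponents for these operators depend on $N$, since the proofs compare volumes of balls and values of $K_s$ at different points. For second-order equations this dependence cannot be avoided: for any fixed ellipticity ratio larger than one, the best exponent is at most exponentially small in $N$, see Proposition \ref{local}.

Our main result is that nonlocal equations behave differently. Theorem \ref{ell} shows that bounded solutions of the homogeneous equation in $B_R$ satisfy
\begin{equation}\label{intro}
|u(x)-u(y)|\le C\left(\frac{\sqrt N\,|x-y|}{R}\right)^{\alpha}\|u\|_\infty\qquad\text{for }x,y\in B_{R/2},
\end{equation}
where \emph{$\alpha$ and $C$ depend only on $q$ and on a lower bound for $s$}. The length $R/\sqrt N$ is the one that already appears in the sharp gradient bound for harmonic functions. A second result, Theorem \ref{par}, is the parabolic counterpart of \eqref{intro}, for fixed $s$ and $a\ge q$.

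The proofs start from the subordination formula
\begin{equation}\label{sub}
K_s(z)\,dz=\int_0^\infty\gamma_\tau(dz)\,\nu(d\tau),\qquad \nu(d\tau)=(1-s)\,\tau^{-1-s}d\tau,
\end{equation}
where $\gamma_\tau$ is the centered Gaussian measure with covariance $\tau\Id$. We add to $x$ a variable $\sigma$, the \emph{clock}, which records the variances $\tau$ of the jumps, and we measure sets by $\gamma_\sigma(dx)\,d\sigma$. Balls play no role in the decay of the oscillation. They are replaced by level sets of Gaussian averages of the solution itself.

\subsection{Connections with applications}
In stochastic control and differential games with jumps, $N$ is the number of state variables and may be very large. If the players can change the jump intensities of an isotropic stable noise by bounded even factors, the value function solves an Isaacs equation built from operators \eqref{op}. Corollary \ref{isaacs} bounds the H\"older seminorm of its gradient independently of the number of variables. For the kinetic and peridynamic models behind \eqref{bs}, Corollary \ref{domain} gives one exponent for all dimensions and all interaction ranges.

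\subsection{Earlier literature}
H\"older estimates for second-order equations with measurable coefficients are due to Krylov and Safonov \cite{KS}, and solutions with small exponents were constructed in \cite{Sa}. For \eqref{op} with $a\ge q$, elliptic estimates were proved in \cite{BL,S1}, and in \cite{CS} uniformly as $s\to1$. The parabolic versions are in \cite{S2,CD}. Kernels that vanish on large sets are treated in \cite{BCF,KRS,SS,Mou}, and the estimate in \cite{BS} is deduced from the last two of these works. In a fixed dimension, \cite{SS} allows more general kernels than we do. In all these results the exponent depends on $N$.

For second-order equations, the influence of the dimension on Hessian integrability is studied in \cite{NT}, and Harnack inequalities for some particular infinite-dimensional operators are proved or disproved in \cite{BG}.

The integral Aleksandrov--Bakelman--Pucci estimate fails for \eqref{op}, see \cite{JX}, and the substitutes used in \cite{CS,SS} depend on $N$. We use an entropy argument instead. Krylov--Safonov estimates for kinetic equations were recently obtained in \cite{HZ,LM}. In \cite{LM} an entropy bound serves as an Aleksandrov estimate, and Lemma \ref{large} is in the same spirit. It is also related to the martingale proof of the entropic central limit theorem in \cite{EMZ}.

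We borrow three further ideas. Steering a process by a change of measure of bounded cost is familiar from asymptotic coupling \cite{H}. Lemma \ref{ink} is a Gaussian version of the ink-spots lemma of \cite{KS}. The barrier in Lemma \ref{growthpar} is modeled on \cite{S2}.

\section{Statement of the main results}

Let $\A$ be the set of even Borel functions $a:\R^N\to[0,1]$. For $q\in(0,1]$ we set
\[
\A_q=\Big\{a\in\A:\ \int_{B_r}a\ge q|B_r|\ \text{ for all }r>0\Big\},\qquad \A_q^0=\{a\in\A:\ a\ge q\}\subset\A_q .
\]
We write $L_a$ for the operator \eqref{op} with coefficient $a=a(z)$, and
\[
M^+u=\sup_{a\in\A_q}L_au,\qquad M^-u=\inf_{a\in\A_q}L_au .
\]
The operators $M_0^\pm$ are defined in the same way from $\A^0_q$.

\begin{defin}[Viscosity inequalities]
Let $u$ be bounded and Borel in $\R^N$ and continuous in an open set $O$. We say that $M^-u\le C_0$ in $O$ if, whenever a $C^2$ function $\varphi$ touches $u$ from below at $x$ in $B_r(x)\subset\subset O$, the function $\varphi_r$ equal to $\varphi$ in $B_r(x)$ and to $u$ elsewhere satisfies $M^-\varphi_r(x)\le C_0$. The other inequalities and equations are understood in the same way. In the parabolic case, test functions are $C^1$ in $t$ and touch $u$ in cylinders $(t-r,t]\times B_r(x)$.
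\end{defin}

Solutions of linear, Bellman, or Isaacs equations with coefficients $a(x,\cdot)\in\A_q$ and right-hand side bounded by $C_0$ satisfy the two inequalities in the next statement. No regularity in $x$ is needed.

\begin{teo}[Dimension-free elliptic estimate]\label{ell}
Let $q\in(0,1]$ and $s_0\in(0,1)$. There exist $\alpha\in(0,1)$ and $C>0$, depending only on $q$ and $s_0$, with the following property. Let $N\ge1$ and $s\in[s_0,1)$, and let $u$ be bounded in $\R^N$ and continuous in $B_R$, with
\[
M^-u\le C_0\quad\text{and}\quad M^+u\ge-C_0\qquad\text{in }B_R .
\]
Then, setting $\varrho=R/\sqrt N$,
\[
|u(x)-u(y)|\le C\Big(\frac{|x-y|}{\varrho}\Big)^\alpha\big(\|u\|_\infty+\varrho^{2s}C_0\big)\qquad\text{for all }x,y\in B_{R/2}.
\]
\end{teo}

\begin{teo}[Dimension-free parabolic estimate]\label{par}
Let $q\in(0,1]$ and $s\in(0,1)$. There exist $\alpha\in(0,1)$ and $C>0$, depending only on $q$ and $s$, with the following property. Let $N\ge1$ and $\varrho=R/\sqrt N$. Let $u$ be bounded in $(-\varrho^{2s},0]\times\R^N$ and continuous in $(-\varrho^{2s},0]\times B_R$, where it satisfies
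\[
\partial_tu-M_0^-u\ge-C_0\quad\text{and}\quad\partial_tu-M_0^+u\le C_0 .
\]
Then, for all $(t,x),(t',y)\in(-\varrho^{2s}/2,0]\times B_{R/2}$,
\[
|u(t,x)-u(t',y)|\le C\Big(\frac{|x-y|+|t-t'|^{1/(2s)}}{\varrho}\Big)^\alpha\big(\|u\|_\infty+\varrho^{2s}C_0\big).
\]
\end{teo}

We do not claim that the parabolic estimate is uniform as $s\to1$.

We now turn to \eqref{bs}. Let $\Omega\ne\R^N$ be open, let $d(x)=\operatorname{dist}(x,\partial\Omega)$, and let the sets $\Omega(x)\subset\Omega$ be measurable. Assume that there are $\zeta\in(0,1/2)$ and sets $\Sigma(x)$ such that
\begin{equation}\label{sigma}
(\Omega(x)-x)\cap B_{\zeta d(x)}=\Sigma(x)\cap B_{\zeta d(x)},\qquad \one_{\Sigma(x)}\in\A_q .
\end{equation}
In \cite{BS} the set $\Sigma$ is independent of $x$ and has density at least $q$ in every annulus $B_{2r}\setminus B_r$. Summing over dyadic annuli gives \eqref{sigma} with the same $q$.

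\begin{cor}[Variable domain of integration]\label{domain}
Assume \eqref{sigma}, $s\in[s_0,1)$, and $|h|\le\Lambda(N/d^2)^s$. Let $u\in C(\Omega)\cap L^\infty(\Omega)$ be a viscosity solution of $hu+\kappa_{N,s}\mathcal L_s(\Omega(x),u)=f$ in $\Omega$. Then, for $x\in\Omega$ and $|x-y|<d(x)/4$,
\[
|u(x)-u(y)|\le C\Big(\frac{\sqrt N|x-y|}{d(x)}\Big)^\alpha\Big(\|u\|_\infty+\frac{d(x)^{2s}}{N^s}\sup_{B_{d(x)/2}(x)}|f|\Big),
\]
with $\alpha=\alpha(q,s_0)$ and $C=C(q,s_0,\zeta,\Lambda)$.
\end{cor}

Since $\alpha$ does not depend on $\Lambda$, the elliptic solutions and the first eigenfunction constructed in \cite{BS} all belong to $C^\alpha_{\rm loc}(\Omega)$ with this exponent.

\begin{cor}[Dimension-free $C^{1,\alpha}$ estimate]\label{isaacs}
Let $s\in[s_0,1)$, let $\{a_{ij}\}$ be any family in $\A_q$, and let $f$ be bounded and Lipschitz. Every bounded continuous viscosity solution of $u-\inf_i\sup_jL_{a_{ij}}u=f$ in $\R^N$ is of class $C^1$ and satisfies
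\[
|\nabla u(x)-\nabla u(y)|\le C\operatorname{Lip}(f)\,|x-y|^\alpha ,
\]
with $\alpha$ and $C$ depending only on $q$ and $s_0$.
\end{cor}

The following example shows that the second-order analogue of Theorem \ref{ell} is false.

\begin{prop}[Second-order equations]\label{local}
Let $\eps\in(0,1)$ and let $N$ be even, with $\eps^2(N-2)\ge32$. There is a nonzero continuous function $u$, positively homogeneous of degree $\alpha_N\in(0,e^{-\eps^2(N-2)/32}]$, such that $\mathcal P^-(D^2u)\le0\le\mathcal P^+(D^2u)$ in $\R^N$ in the viscosity sense. Here $\mathcal P^\pm$ are the Pucci operators with ellipticity constants $1-\eps$ and $1+\eps$.
\end{prop}

This is compatible with the uniformity of Theorem \ref{ell} as $s\to1$. By Lemma \ref{jump}, the matrices arising in that limit stay at bounded Hilbert--Schmidt distance from the multiples of the identity. The matrices in the example are at distance $\eps\sqrt N$.

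\section{Preliminary material}

Unless otherwise stated, constants depend only on $q$ and $s_0$. We write $|\cdot|$ for the Hilbert--Schmidt norm of matrices and tensors. Convolution with $\gamma_\tau$ is denoted by $P_\tau$, and convolution with the centered Gaussian measure of covariance matrix $\Gamma$ by $P^\Gamma$.

Since $\gamma_\tau$ is a mixture of uniform distributions on centered balls,
\begin{equation}\label{mass}
\int a\,d\gamma_\tau\ge q\qquad\text{for all }a\in\A_q,\ \tau>0 .
\end{equation}
Moreover, $\gamma_\tau(\{|z|\ge R\})\le\min\{N\tau/R^2,1\}$. A direct computation and \eqref{sub} then give
\begin{equation}\label{tail}
\int_0^\infty\min\{\tau/r,1\}\,\nu(d\tau)=\frac{r^{-s}}s,\qquad\int_{|z|\ge R}K_s(z)\,dz\le\frac1s\Big(\frac N{R^2}\Big)^s .
\end{equation}

\subsection{Gaussian estimates}
Let $\Ent$ denote relative entropy. We use three classical inequalities. For probability measures $\QQ,\PP$ and any event $G$,
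\begin{equation}\label{ent}
\QQ(G)\log\frac1{\PP(G)}\le\Ent(\QQ|\PP)+\log2 .
\end{equation}
Gross's inequality \cite{G} states that $\int f^2\log f^2\,d\gamma_\tau\le2\tau\int|\nabla f|^2d\gamma_\tau$ if $\int f^2d\gamma_\tau=1$. Together with Jensen's inequality, it gives, for Lipschitz $f$,
\begin{equation}\label{lsi}
P_\tau(f^2)\,\log\frac1{P_\tau\one_{\{f\ne0\}}}\le2\tau P_\tau(|\nabla f|^2).
\end{equation}
Talagrand's inequality \cite{T} states that any probability measure $\mu$ admits a coupling $(z,w)$ with $\gamma_\tau$ such that
\begin{equation}\label{tal}
\E|z-w|^2\le2\tau\Ent(\mu|\gamma_\tau).
\end{equation}
One can take the triangular coupling, which depends measurably on parameters.

Let $f$ be bounded and $F=P_rf$. Parseval's identity for Hermite polynomials reads
\begin{equation}\label{pars}
\sum_{k\ge0}\frac{r^k}{k!}|D^kF|^2=P_r(f^2).
\end{equation}
For fixed $x$ and $\tau$, let $F(x+z)=\sum_kF_k(z)$ be the Hermite expansion in $L^2(\gamma_\tau)$. The term $F_k$ has the parity of $k$, and
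\[
F_0=P_\tau F(x),\qquad F_2(z)=\tfrac12D^2P_\tau F(x):(z\otimes z-\tau\Id).
\]
Since $\|F_k\|^2_{L^2(\gamma_\tau)}=\tau^k|D^kP_{r+\tau}f(x)|^2/k!$, identity \eqref{pars} implies
\begin{equation}\label{chaos}
\Big\|\sum_{k\ge j}F_k\Big\|_{L^2(\gamma_\tau)}\le\Big(\frac\tau r\Big)^{j/2}\|f\|_\infty .
\end{equation}

\begin{lemma}[One jump]\label{jump}
Let $\mu\le\gamma_\tau/q$ be a symmetric probability measure with covariance $\tau A$. Set $H=\sqrt{2/q}$ and $\ell=q^2/4$. Then, for every unit vector $e$,
\begin{equation}\label{cov}
\int|z\cdot e|\,d\mu\ge\frac{q\sqrt\tau}2,\qquad A\ge\ell\,\Id,\qquad|A-\Id|\le H .
\end{equation}
Moreover, if $F=P_rf$ with $f$ bounded, then
\begin{equation}\label{lind}
\Big|\int F(x+z)\,\mu(dz)-P^{\tau A}F(x)\Big|\le C\Big(\frac\tau r\Big)^2\|f\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
The density of $z\cdot e$ is at most $(q\sqrt{2\pi\tau})^{-1}$, so its first absolute moment is at least $q\sqrt{2\pi\tau}/4$. This gives the first two bounds. If $Q$ is symmetric and $|Q|=1$, the function $Q:(z\otimes z/\tau-\Id)$ has norm $\sqrt2$ in $L^2(\gamma_\tau)$, hence norm at most $H$ in $L^2(\mu)$. Its mean with respect to $\mu$ is $Q:(A-\Id)$, which gives the third bound.

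Let $p(\theta)=P^{\tau(\Id+\theta(A-\Id))}F(x)$ for $\theta\in[0,1]$. Then $p(0)=F_0$ and $p'(0)=\int F_2\,d\mu$. By \eqref{pars},
\[
|p''|\le\tfrac14\tau^2H^2\sup|D^4F|\le C(\tau/r)^2\|f\|_\infty .
\]
The terms $F_1$ and $F_3$ have zero mean with respect to $\mu$. Hence \eqref{lind} follows from \eqref{chaos} with $j=4$.
\end{proof}

\subsection{The clock variable}
For a bounded continuous function $\varphi$ on $[0,\infty)\times\R^N$, we define the seminorm
\[
\sn\varphi=\int_0^\infty\sup_{\sigma\ge0,\ x\in\R^N,\ a\in\A}\Big|\int\big(\varphi(\sigma+\tau,x+z)-\varphi(\sigma,x)\big)a(z)\,\gamma_\tau(dz)\Big|\,\nu(d\tau).
\]
If $\varphi$ does not depend on $\sigma$, it bounds $|L_a\varphi|$, by \eqref{sub}. Replacing $\varphi$ by $\varphi(r\sigma,\sqrt rx)$ multiplies $\sn\varphi$ by $r^s$. For a Borel function $g:\R^N\to[0,1]$, we set
\[
\Phi[g](\sigma,x)=\int_1^2P_{T-\sigma}g(x)\,dT\qquad\text{for }0\le\sigma<1 .
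\]

\begin{lemma}[Barriers]\label{barrier}
Let $\chi\in C^1([0,\infty))$ vanish on $[3/4,\infty)$, and let $\Theta\in C^2([0,1])$. Then $\sn{\chi(\sigma)\Theta(\Phi[g])}\le C/s$, where $C$ depends only on $\chi$ and $\Theta$.
\end{lemma}

\begin{proof}
By \eqref{tail}, it suffices to bound the inner integral by $C\tau$ for $\sigma<3/4$ and $\tau\le1/8$. In this range, $F=\Phi[g](\sigma+\tau,\cdot)$ has the form $P_{1/8}f$ with $0\le f\le1$, and $P_\tau F=\Phi[g](\sigma,\cdot)$. Hence
\[
Z(z):=\Phi[g](\sigma+\tau,x+z)-\Phi[g](\sigma,x)=\sum_{k\ge1}F_k(z).
\]
Since $a$ is even and $F_1$ is odd, \eqref{chaos} gives $|\int Za\,d\gamma_\tau|\le8\tau$ and $\int Z^2d\gamma_\tau\le8\tau$. We conclude by Taylor's formula for $\Theta$ and the bound $|\chi(\sigma+\tau)-\chi(\sigma)|\le C\tau$.
\end{proof}

\subsection{Truncation of the small jumps}
For $\rho>0$, let $\nu_\rho$ be the restriction of $\nu$ to $(\rho,\infty)$, and let $\omega=1/\nu((\rho,\infty))$. We define $L_a^\rho$ and $M^-_\rho$ by replacing $\nu$ with $\nu_\rho$ in \eqref{sub}. The next lemma is qualitative, and the constants in its proof may depend on all the data, including $N$ and $s$.

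\begin{lemma}[Truncation]\label{trunc}
Let $u$ be bounded and uniformly continuous in $\R^N$. Assume that $M^-u\le C_0$, with $C_0\ge0$, in an open ball $O$ containing the closed ball $D$. Given $\eps>0$, for all small $\rho$ there is a bounded continuous $v$ such that
\[
\|v-u\|_\infty\le\eps\qquad\text{and}\qquad M^-_\rho v\le C_0+\eps\ \text{ in }D .
\]
\end{lemma}

\begin{proof}
Fix $k>0$. On bounded uniformly continuous functions, the map $v\mapsto v+\omega M_\rho^-v$ preserves the order and commutes with the addition of constants, so it is nonexpansive. By the contraction principle, the equation
\[
v-kM^-_\rho v=u
\]
has a unique solution $v=\mathcal Ru$. The map $\mathcal R$ is nonexpansive and commutes with translations. Thus $\|v\|_\infty\le\|u\|_\infty$, and $v$ inherits the modulus of continuity $\varpi$ of $u$. For $w\in C_b^2(\R^N)$ we have $\mathcal R(w-kM_\rho^-w)=w$, whence $\|v-u\|_\infty\le2\|u-w\|_\infty+kC(w)$. Therefore $\|v-u\|_\infty\le o_k$, where $o_k>0$ is independent of $\rho$ and tends to zero with $k$.

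Now let $w$ be a mollification of $v$ at a scale $\delta$ with $\varpi(\delta)\le o_k$. The inequality $v-kL^\rho_av\le u$ holds for every $a\in\A_q$. Mollifying it and restoring the small jumps, we get
\begin{equation}\label{moll}
w-kM^-w\le u+\varpi(\delta)+kC(\delta)\rho^{1-s},\qquad\|w-u\|_\infty\le2o_k .
\end{equation}
Take a smooth $\xi\ge0$ that vanishes on $D$ and equals $1$ outside a compact subset of $O$. Set $m=\sup(w-2o_k\xi-u)$. If $m>0$, it is attained at some $\bar x\in O$, and the viscosity inequality gives $M^-w(\bar x)\le C_0+Co_k$. By \eqref{moll}, whatever the sign of $m$,
\[
m\le k(C_0+Co_k)+\varpi(\delta)+kC(\delta)\rho^{1-s}.
\]
In $D$ we have $M^-_\rho v=(v-u)/k\le(m+\varpi(\delta))/k$. It remains to choose $k$, then $\delta$, and then $\rho$ small.
\end{proof}

\section{The hitting estimate}

This section contains the core of the proof of Theorem \ref{ell}. It is not needed for Theorem \ref{par}.

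A \emph{$\rho$-chain} is a time-homogeneous Markov chain $(S_n,X_n)$ on $\R\times\R^N$ whose increment $(\tau_n,z_n)=(S_{n+1}-S_n,X_{n+1}-X_n)$ has, from each state, a law of the form $\pi(d\tau)\mu_\tau(dz)$. The probability measures $\pi$ and $\mu_\tau$ may depend on the state and satisfy
\begin{equation}\label{chain}
q\,\omega\nu_\rho\le\pi\le q^{-1}\omega\nu_\rho,\qquad\mu_\tau\ \text{is symmetric},\qquad\mu_\tau\le\gamma_\tau/q .
\end{equation}
This class is invariant under translations. The scaling $(\sigma,x)\mapsto(r\sigma,\sqrt rx)$ turns $\rho$-chains into $r\rho$-chains.

For Borel sets $G,E\subset\R\times\R^N$, we write $G\to_cE$ if there is $\rho_0>0$ such that every $\rho$-chain with $\rho<\rho_0$, started at any point of $G$, visits $E$ with probability at least $c$. The number $\rho_0$ may depend on all the data. By the strong Markov property, $G\to_cE'$ and $E'\to_{c'}E$ imply $G\to_{cc'}E$. We also set
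\[
E_T=\{x:(T,x)\in E\},\qquad\m(E)=\int_0^\infty\gamma_T(E_T)\,dT .
\]

\begin{teo}[Hitting estimate]\label{hit}
There is $c=c(q,s_0)>0$ such that $\{(0,0)\}\to_cE$ for every Borel set $E\subset[1/2,2]\times\R^N$ with $\m(E)\ge1/8$.
\end{teo}

The proof rests on three lemmas. Given a Borel set $E$ and an interval $I=(b,b+r]$, we put
\[
\sigma_I=b-r,\qquad\Phi_I(\sigma,x)=\frac1r\int_IP_{T-\sigma}\one_{E_T}(x)\,dT\quad\text{for }\sigma<b .
\]
If $W$ is a standard Brownian motion, $\Phi_I(\sigma,W_\sigma)$ is a continuous martingale with values in $[0,1]$.

\begin{lemma}[Sets of large density]\label{large}
There are $\eta\in(0,1/8)$ and $c>0$ such that, for all $E$ and $I$,
\[
\big\{(\sigma,x):\ \sigma_I\le\sigma\le\sigma_I+|I|/2,\ \ \Phi_I(\sigma,x)\ge1-4\eta\big\}\to_cE .
\]
\end{lemma}

\begin{proof}
After a translation and a scaling, the chain starts at $(0,0)$, $I\subset[1/2,2]$ has length one, and $\int_I\gamma_T(E_T^c)\,dT\le4\eta$. We take $\rho<1/2$. Let $\mathcal F_n$ be generated by the first $n$ steps.

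\textbf{Step 1: Predicting the covariance.} Let $\tau_nA_n$ be the covariance of the measure $\mu_{\tau_n}$ used at step $n$. Set $A(\sigma)=A_n$ on $(S_n,S_{n+1}]$ and $A(\sigma)=\Id$ for $\sigma\le0$. Fix a smooth, compactly supported function $k$ on $[0,\infty)$ with
\[
k(0)=-1,\qquad\int k=1,\qquad\int k^-\le\frac{\ell}{2+2H}.
\]
For $T\in I$, $0\le\sigma<T$, and $r=T-\sigma$, define
\[
\Gamma(\sigma)=\int_{-\infty}^\sigma k\Big(\frac{\sigma-\sigma'}{T-\sigma}\Big)A(\sigma')\,d\sigma'=r\int_0^\infty k(\xi)A(\sigma-\xi r)\,d\xi .
\]
With $\beta=\ell/4$, the bounds \eqref{cov} give
\begin{equation}\label{gamma}
\Gamma(0)=T\,\Id,\qquad\Gamma\ge2\beta r\,\Id,\qquad|\Gamma/r-\Id|\le2H .
\end{equation}
The function $\psi(\xi)=(1+\xi)k'(\xi)$ has integral $-k(0)-\int k=0$. Differentiating, we obtain
\[
\Gamma'=-A+e_T,\qquad e_T(\sigma)=\int_0^\infty\psi(\xi)\big(A(\sigma-\xi r)-\Id\big)\,d\xi .
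\]
Extend $\psi$ by zero. Since $\hat\psi(0)=0$, the integral $\int_0^\infty|\hat\psi(\xi)|^2d\xi/\xi$ is finite. We change variables from $(\sigma,T)$ to $(\sigma,r)$ and apply Plancherel's theorem in $\sigma$ to $(A-\Id)\one_{(0,2]}$. This gives, along every path,
\begin{equation}\label{planch}
\int_I\int_0^T\frac{|e_T(\sigma)|^2}{T-\sigma}\,d\sigma\,dT\le C\int_0^2|A(\sigma)-\Id|^2d\sigma\le C .
\end{equation}

\textbf{Step 2: A logarithmic test function.} Set $L=\log(1/\eta)$ and
\[
f=\max\{\eta,\one_{E_T^c}\},\qquad g(\sigma,\cdot)=\log P_{\beta r}f,\qquad V(\sigma,\cdot)=P^{\Gamma-\beta r\Id}g(\sigma,\cdot).
\]
Both $g$ and $V$ take values in $[-L,0]$. Let $Y^2=P^{\Gamma-\beta r\Id}(|\nabla g|^2)$. By \eqref{gamma}, Jensen's inequality, and \eqref{pars} applied to each $\partial_jg$, we have $|D^2V|^2\le Y^2/(\beta r)$. Since $\partial_\sigma g=-\frac\beta2(\Delta g+|\nabla g|^2)$,
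\begin{equation}\label{pde}
\partial_\sigma V+\tfrac12A:D^2V=\tfrac12e_T:D^2V-\tfrac\beta2Y^2\le\frac{|e_T|^2}{8\beta^2r}.
\end{equation}

Let $\eps\in(0,1/2]$ and $r_n=T-S_n$, and let $n_T$ be the first $n$ with $\tau_n>\eps r_n$. This index is bounded, because $\tau_n>\rho$. Moreover $r_n>\rho$ for all $n\le n_T$, since $r_0>\rho$ and $r_{n+1}\ge\tau_n$ for $n<n_T$.

Condition on $\mathcal F_n$ and $\tau_n$. This determines the event $\{n<n_T\}$ and, on this event, the function $V$ up to clock $S_{n+1}$. We integrate the derivative of $\sigma\mapsto P^{(\sigma-S_n)A_n}V(\sigma,\cdot)(X_n)$ over $(S_n,S_{n+1})$, using \eqref{pde}. We then apply \eqref{lind} to $V(S_{n+1},\cdot)$, which is the image under $P_{\beta r_{n+1}}$ of a function bounded by $L$. Since $r_{n+1}\ge r_n/2$, on $\{n<n_T\}$ we get
\begin{equation}\label{step}
\E\big[V(S_{n+1},X_{n+1})\,\big|\,\mathcal F_n,\tau_n\big]\le V(S_n,X_n)+\int_{S_n}^{S_{n+1}}\frac{|e_T|^2\,d\sigma}{8\beta^2(T-\sigma)}+CL\Big(\frac{\tau_n}{r_n}\Big)^2 .
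\end{equation}

Let $p_n=\PP(\tau_n>\eps r_n\,|\,\mathcal F_n)$. For every nonnegative adapted sequence $U_n$,
\begin{equation}\label{comp}
\E\,U_{n_T}=\E\sum_{n\le n_T}U_np_n .
\end{equation}
By \eqref{chain},
\[
\E\big[(\tau_n/r_n)^2\one_{\{\tau_n\le\eps r_n\}}\,\big|\,\mathcal F_n\big]\le q^{-2}\eps^2p_n .
\]
Indeed, the left-hand side vanishes if $\eps r_n\le\rho$. Otherwise it is at most $q^{-1}\omega(1-s)\eps^2(\eps r_n)^{-s}$, while $p_n\ge q\omega(1-s)(\eps r_n)^{-s}$. Hence \eqref{comp} gives $\E\sum_{n<n_T}(\tau_n/r_n)^2\le q^{-2}\eps^2$.

By Jensen's inequality, $V(0,0)\le\log P_Tf(0)$, and the average of the latter over $T\in I$ is at most $\log(5\eta)$. Summing \eqref{step}, integrating in $T$, and using \eqref{planch}, we find
\begin{equation}\label{logest}
\int_I\E\big[V(S_{n_T},X_{n_T})+L\big]\,dT\le C+CL\eps^2 .
\end{equation}

\textbf{Step 3: Back to isotropic averages.} Let $Z_n=P_{r_n}\one_{E_T^c}(X_n)$. Suppose that $V(S_n,X_n)+L\le\delta L$, with $\eta\le\delta<1/2$. By convexity, $e^g\le\eta+(g+L)/L$. Therefore
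\[
P^{\Gamma(S_n)}\one_{E_T^c}(X_n)\le P^{\Gamma(S_n)}f(X_n)\le2\delta .
\]
Let $\lambda_i$ be the eigenvalues of $\Gamma(S_n)/r_n$. By \eqref{gamma}, the entropy of $\gamma_{r_n}$ relative to the Gaussian measure of covariance $\Gamma(S_n)$ is
\[
\tfrac12\sum_i(\lambda_i^{-1}-1+\log\lambda_i)\le\tfrac12\sum_i\frac{(\lambda_i-1)^2}{\lambda_i}\le\frac{H^2}\beta .
\]
By \eqref{ent}, we can fix $\delta=\delta(q)$ so small that these bounds force $Z_n\le q/2$. We next fix $\eps$ and $\eta<\min\{\delta,1/8\}$ so small that the right-hand side of \eqref{logest} is at most $\delta L/2$. Markov's inequality gives
\begin{equation}\label{half}
\int_I\PP(Z_{n_T}\le q/2)\,dT\ge\tfrac12 .
\end{equation}

\textbf{Step 4: Landing in $E$.} Set
\[
\mathcal J=\omega(1-s)\int_I\E\sum_{n\le n_T}\one_{\{Z_n\le q/2\}}\,r_n^{-s}\,dT .
\]
Since $p_n\le(qs\eps)^{-1}\omega(1-s)r_n^{-s}$, relations \eqref{comp} and \eqref{half} give $\mathcal J\ge qs\eps/2$.

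If $r_n>\rho$, the conditional density of $S_{n+1}$ at $T$ is at least $q\omega(1-s)r_n^{-1-s}$. If also $Z_n\le q/2$, then $\mu_{r_n}(E_T-X_n)\ge1/2$. Consequently,
\[
\E\sum_{n\ge0}\tau_n\one_{\{S_{n+1}\in I,\ (S_{n+1},X_{n+1})\in E\}}\ge\frac q2\,\mathcal J .
\]
The sum is at most $2$ and vanishes unless the chain visits $E$. The lemma follows with $c=q^2s_0\eps/8$.
\end{proof}

From now on $\eta$ is fixed. For $m\ge1$ and $p\in(0,1)$, we define
\begin{gather*}
F_I=\{x:\ \Phi_I(\sigma_I,x)>1-3\eta\},\\
G_I(m,p)=\big\{(\sigma,x):\ 0<\sigma_I-\sigma\le m|I|,\ \ P_{\sigma_I-\sigma}\one_{F_I}(x)\ge p\big\}.
\end{gather*}

\begin{lemma}[Steering]\label{steer}
There is $c=c(q,s_0,m,p)>0$ such that $G_I(m,p)\to_cE$ for all $E$ and $I$.
\end{lemma}

\begin{proof}
We may assume that $|I|=1$ and that the chain starts at $(0,0)\in G_I(m,p)$. It suffices to reach the set of Lemma \ref{large}. Let $\delta=p\eta^2/64$, let $\lambda$ be a large number to be chosen, and let $\delta_1=\min\{\delta,1/(4\lambda^2)\}$. Let $n_*$ be the first $n$ with $S_n>\sigma_I+2\delta$.

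We define a new law $\QQ$ for the chain, together with a path $W$ starting from $0$. At step $n$, let $D_n=X_n-W_{S_n}$, and let $e$ be a unit vector with $D_n=|D_n|e$. Draw $\tau=\tau_n$ from $\pi$ conditioned on $\{\tau\le\delta_1\}$. Then draw $z_n$ from
\[
\tilde\mu(dz)=\big(1-\lambda\sqrt\tau\operatorname{sign}(z\cdot e)\big)\mu_\tau(dz).
\]
This is a probability measure, with $\tilde\mu\le2\gamma_\tau/q$ and $\Ent(\tilde\mu|\mu_\tau)\le\lambda^2\tau$. Couple $z_n$, as in \eqref{tal}, with an increment $W_{S_{n+1}}-W_{S_n}$ of law $\gamma_\tau$, and fill in $W$ by a Brownian bridge. Given the past and $\tau_n$, the new piece of $W$ is a Brownian path of length $\tau_n$. Hence $W$ is a standard Brownian motion under $\QQ$.

By \eqref{cov} and \eqref{tal}, the mean of $|D_{n+1}|^2-|D_n|^2$, given the past and $\tau_n$, is at most $-q\lambda\tau_n|D_n|+2\tau_n\log(2/q)$. Since $S_{n_*}\le m+1$,
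\[
\E_\QQ\sum_{n<n_*}\tau_n|D_n|\le\frac{2(m+1)\log(2/q)}{q\lambda}.
\]
The numbers $\tau_n$ with $S_n\in[\sigma_I,\sigma_I+2\delta]$ add up to at least $\delta$. We can thus fix $\lambda=\lambda(q,s_0,m,p)$ so that, with $\QQ$-probability at least $1-p/4$, one of these indices satisfies $|D_n|\le\eta/4$.

By \eqref{pars}, $|\nabla\Phi_I|\le\sqrt2$ for $\sigma\le\sigma_I+1/2$. By Doob's inequality, on $[\sigma_I,\sigma_I+2\delta]$ the martingale $\Phi_I(\sigma,W_\sigma)$ stays within $\eta/2$ of its value at $\sigma_I$, except with probability $16\delta/\eta^2=p/4$. Finally, $\QQ(W_{\sigma_I}\in F_I)\ge p$. Altogether, the event
\[
G=\big\{\Phi_I(S_n,X_n)\ge1-4\eta\ \text{ for some }n\text{ with }S_n\in[\sigma_I,\sigma_I+2\delta]\big\}
\]
satisfies $\QQ(G)\ge p/2$.

It remains to estimate the entropy. For small $\rho$ we have $\pi(\tau>\delta_1)\le1/2$. The conditioning of one step then costs
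\[
-\log\pi(\tau\le\delta_1)\le2\pi(\tau>\delta_1)\le\frac{2\omega\delta_1^{-s}}{qs_0}.
\]
Again for small $\rho$, the conditioned mean of $\tau$ is at least $q\omega(\delta_1^{1-s}-\rho^{1-s})\ge q\omega\delta_1^{1-s}/2$. Extend the original law $\PP$ by drawing the pieces of $W$ with the same conditional law, given $(\tau_n,z_n)$ and the past, as under $\QQ$. The chain rule for the entropy, up to step $n_*$, gives
\[
\Ent(\QQ|\PP)\le\Big(\lambda^2+\frac4{q^2s_0\delta_1}\Big)\E_\QQ S_{n_*}\le C(q,s_0,m,p).
\]
By \eqref{ent}, $\PP(G)\ge c(q,s_0,m,p)$.
\end{proof}

The last lemma concerns Brownian motion only. The doubling property used in the classical covering argument is not available, and \eqref{lsi} takes its place.

\begin{lemma}[Gaussian ink spots]\label{ink}
There are $m\ge5$ and $p\in(0,1)$, depending only on $\eta$, with the following property. Let $E\subset[b_0,2]\times\R^N$ be a Borel set with $\m(E)\ge1/8$. Let $r_0$ be a negative power of $2$ such that $b_1:=b_0-(2m+2)r_0>0$. Then one of the following holds:
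\begin{itemize}
\item[(a)] $(0,0)\in G_I(4/r_0,\eta/512)$ for some interval $I$;
\item[(b)] some finite union $E'\subset[b_1,2]\times\R^N$ of sets $G_I(2m,p)$ satisfies $\m(E')\ge(1+\eta/2)\m(E)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal D$ consist of the dyadic intervals $(b,b+r_0]$ that meet $[b_0,2]$, together with all their dyadic subintervals. Note that $G_I(2m,p)\subset[b_1,2]\times\R^N$ for all $I\in\mathcal D$. Let $W$ be a Brownian motion starting from $0$.

\textbf{Step 1: An energy bound.} Let $I_k(T)\in\mathcal D$ be the interval of length $2^{-k}r_0$ containing $T$. The clocks $\sigma_{I_k(T)}$ increase to $T$. With respect to $dT\otimes\PP$, the variable
\[
M_k=\Phi_{I_k}(\sigma_{I_k},W_{\sigma_{I_k}})
\]
is the conditional expectation of $\one_E(T,W_T)$ given $I_k$ and the path up to $\sigma_{I_k}$. Hence $M_k$ is a martingale converging almost everywhere to $\one_E(T,W_T)$. The squared $L^2$ norms of its increments add up to at most $\m(E)$.

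Both children $I'$ of an interval $I$ satisfy $\sigma_{I'}\ge\sigma_I+|I|/2$. By Jensen's inequality, on $\{I_k=I\}$ the conditional variance of $M_{k+1}$ is at least that of $\Phi_I(\sigma_I+|I|/2,W_{\sigma_I+|I|/2})$. By \eqref{pars}, this is at least $\frac{|I|}2|\nabla\Phi_I(\sigma_I,W_{\sigma_I})|^2$. Therefore
\begin{equation}\label{energy}
\sum_{I\in\mathcal D}|I|^2\,\E|\nabla\Phi_I(\sigma_I,W_{\sigma_I})|^2\le2\m(E).
\end{equation}

\textbf{Step 2: Selection.} Let $J=(b,b+r]\in\mathcal D$, with dyadic parent $\hat J$. Call $J$ \emph{marked} if $\Phi_I(\sigma,W_\sigma)\ge1-\eta$ for some child $I$ of $J$ and some $\sigma\in[\sigma_{\hat J},\sigma_J]$. Let $\vartheta_J\in[b-3r,b-r]$ be the first such $\sigma$. Markov's inequality for $1-\Phi_I$ shows that, given the path up to $\vartheta_J$,
\begin{equation}\label{stay}
\Phi_I(\sigma_I,W_{\sigma_I})\ge1-2\eta\ \text{ for some child $I$ of $J$, with probability at least }\tfrac12 .
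\end{equation}
If an interval of length $r_0$ is marked with probability at least $\eta/128$, then \eqref{stay} gives (a) for one of its children. We may thus assume that
\begin{equation}\label{top}
\sum_{|J|=r_0}|J|\,\PP(J\text{ marked})\le\frac\eta{64}\le\frac\eta8\m(E).
\end{equation}

Call $J$ \emph{selected} if it is a maximal marked interval in $\mathcal D$. This is decided by clock $\vartheta_J$. The selected intervals are disjoint. Since $M_k\to\one_E(T,W_T)$, they almost surely cover almost every $T$ with $(T,W_T)\in E$. Hence
\[
\m(E)=\sum_{J\in\mathcal D}|J|\,\E\big[\one_{\{J\text{ selected}\}}\Phi_J(\vartheta_J,W_{\vartheta_J})\big].
\]
If $J$ is selected and $|J|<r_0$, then $\Phi_J(\vartheta_J,W_{\vartheta_J})\le1-\eta$. When $\vartheta_J=\sigma_{\hat J}$, this holds because $\hat J$ is not marked. Otherwise it holds by continuity, since $\Phi_J$ is the average of the functions of its two children. With \eqref{top}, we find
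\[
\sum_{|J|<r_0}|J|\,\PP(J\text{ selected})\ge\frac{1-\eta/8}{1-\eta}\,\m(E)\ge\Big(1+\frac{7\eta}8\Big)\m(E).
\]
Choose a finite subfamily $\mathcal D'$ whose contribution to this sum is at least $(1+3\eta/4)\m(E)$. Let $E'$ be the union of the sets $G_I(2m,p)$ over all children $I$ of intervals in $\mathcal D'$.

\textbf{Step 3: Stacking.} For $J=(b,b+r]$, let $J^*=(b-mr,b-4r]$. Consider any finite family of intervals $J$, and let $(c,c']$ be a component of $\bigcup J^*$. Each $J$ with $J^*\subset(c,c']$ lies in $(c,c'+5(c'-c)/(m-4)]$. Hence $|\bigcup J^*|\ge\frac{m-4}{m+1}|\bigcup J|$. We apply this to the selected intervals of $\mathcal D'$ and take expectations. For $m=m(\eta)$ large, we obtain
\begin{equation}\label{stack}
\m(E')\ge\Big(1+\frac{5\eta}8\Big)\m(E)-\sum_{J\in\mathcal D'}\int_{J^*}\PP\big(J\text{ selected},\ (\sigma,W_\sigma)\notin E'\big)\,d\sigma .
\end{equation}

Let $\sigma\in J^*$. Then $\sigma<\vartheta_J$, and $0<\sigma_I-\sigma\le2m|I|$ for both children $I$ of $J$. By \eqref{stay}, the probability in \eqref{stack} is at most
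\[
2\sum_{I\text{ child of }J}\PP\big(\Phi_I(\sigma_I,W_{\sigma_I})\ge1-2\eta,\ \ P_{\sigma_I-\sigma}\one_{F_I}(W_\sigma)<p\big).
\]
The function $f=(\Phi_I(\sigma_I,\cdot)-1+3\eta)^+$ satisfies $\{f\ne0\}=F_I$, and $f\ge\eta$ where $\Phi_I(\sigma_I,\cdot)\ge1-2\eta$. Applying \eqref{lsi} to $f$ at the point $W_\sigma$, we bound the last expression by
\[
\sum_{I\text{ child of }J}\frac{8m|I|}{\eta^2\log(1/p)}\,\E|\nabla\Phi_I(\sigma_I,W_{\sigma_I})|^2 .
\]
Since $|J^*|\le2m|I|$, estimate \eqref{energy} bounds the sum in \eqref{stack} by $32m^2\m(E)/(\eta^2\log(1/p))$. For small $p$ this is at most $\eta\,\m(E)/8$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hit}]
Choose $n_0$ with $(1+\eta/2)^{n_0}>16$, and then $r_0$ with $n_0(2m+2)r_0\le1/4$. Starting from $E^0=E$, apply Lemma \ref{ink} repeatedly, and set $E^{j+1}=(E^j)'$ as long as (b) holds. For $j\le n_0$ these sets lie in $[1/4,2]\times\R^N$, so $\m(E^j)\le2$. Hence (a) must hold for some $E^j$ with $j<n_0$. By Lemma \ref{steer},
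\[
\{(0,0)\}\to_cE^j\to_cE^{j-1}\to_c\dots\to_cE^0,
\]
where $c$ and $n_0$ depend only on $q$ and $s_0$.
\end{proof}

\section{H\"older regularity}

We prove an elliptic and a parabolic growth lemma, and then apply the same iteration to both. Below, $D$ is a closed ball and $O\supset D$ is an open ball.

\begin{lemma}[Elliptic growth lemma]\label{growth}
There are $\eps_0,c_0\in(0,1/2)$, depending only on $q$ and $s_0$, with the following property. Let $u$ be bounded and uniformly continuous, with $M^-u\le\eps_0$ in $O$. Let $\sn\varphi\le\eps_0$, and let $g:\R^N\to[0,1]$ be continuous. Assume that
\begin{equation}\label{above}
u+\varphi\ge g\ \text{ everywhere},\qquad u+\varphi\ge1\ \text{ for }x\notin D .
\end{equation}
Then $u(x)+\varphi(\sigma,x)\ge c_0$ whenever $\sigma\le1/2$ and $\Phi[g](\sigma,x)\ge1/4$.
\end{lemma}

\begin{proof}
Fix such a point $(\sigma,x)$. Let $\eps\le\eps_0/2$, let $\rho$ be small, and take $v$ from Lemma \ref{trunc}. The functions $L_a^\rho v$ and $M_\rho^-v$ are continuous. Hence there is a Borel map $y\mapsto a_y\in\A_q$, with countably many values, such that $L^\rho_{a_y}v(y)\le M_\rho^-v(y)+\eps$.

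Consider the chain started at $(\sigma,x)$ whose increment from position $y$ has law proportional to $a_y(z)\gamma_\tau(dz)\nu_\rho(d\tau)$. By \eqref{mass}, the total mass of this measure lies in $[q/\omega,1/\omega]$, and the chain is a $\rho$-chain. The sequence $U_n=v(X_n)+\varphi(S_n,X_n)$ satisfies
\[
\E[U_{n+1}-U_n\,|\,\mathcal F_n]\le3\eps_0\,\omega/q\qquad\text{if }X_n\in D .
\]
Let $E=[1,2]\times\{g\ge1/8\}$. Let $n_*$ be the first $n$ such that $(S_n,X_n)\in E$, or $X_n\notin D$, or $S_n>2$. Then $\sum_{n<n_*}\min\{\tau_n,1\}\le3$. By \eqref{tail}, for small $\rho$ each term has conditional mean at least $q\omega/2$. Hence $\omega\,\E n_*\le6/q$.

The translate $E-(\sigma,x)$ satisfies the assumptions of Theorem \ref{hit}, so the chain visits $E$ with probability at least $c$. On this event, \eqref{above} gives $u+\varphi\ge1/8$ at step $n_*$. Since $u+\varphi\ge0$ everywhere, optional stopping yields
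\[
u(x)+\varphi(\sigma,x)\ge c/8-18\eps_0/q^2-2\eps .
\]
This is at least $c/16$ if $\eps_0$ is small.
\end{proof}

For functions $\varphi(t,\sigma,x)$, we put $\|\varphi\|_*=\sup_t\sn{\varphi(t,\cdot,\cdot)}+\|\partial_t\varphi\|_\infty$.

\begin{lemma}[Parabolic growth lemma]\label{growthpar}
There are $\eps_0,c_0,\delta\in(0,1/2)$ and a continuous probability density $\xi$ supported in $[-2\delta,-\delta]$, all depending only on $q$ and $s$, with the following property. Let $u$ be bounded and continuous in $(-1,0]\times\R^N$, with $\partial_tu-M_0^-u\ge-\eps_0$ in $(-1,0]\times O$. Let $\varphi$ be smooth and bounded, with $\|\varphi\|_*\le\eps_0$. Let $g=g(t,x)$ be continuous with values in $[0,1]$, and assume \eqref{above}. Then, with $\bar g=\int\xi(t)g(t,\cdot)\,dt$, we have $u+\varphi\ge c_0$ whenever $t\ge-\delta$, $\sigma\le1/2$, and $\Phi[\bar g](\sigma,x)\ge1/4$.
\end{lemma}

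\begin{proof}
Fix a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. Let $C_1$ be the bound of Lemma \ref{barrier} for this $\chi$ and $\Theta(y)=y$. Set
\[
\lambda=\frac{q(1-s)}8,\qquad\delta=\frac1{16(C_1+2)},\qquad\eps_0=\frac{\lambda\delta}4,\qquad c_0=\frac{\lambda\delta}8,
\]
and choose $\xi\le2/\delta$. For $t\in[-2\delta,0]$, define
\[
b(t,\sigma,x)=\lambda\delta\Big(\chi(\sigma)\,\Phi\Big[\int_{-2\delta}^t\xi(t')g(t',\cdot)\,dt'\Big](\sigma,x)-(C_1+2)(t+2\delta)\Big).
\]
At the points in the statement we have $b\ge c_0$. It is thus enough to prove that $u+\varphi\ge b$.

We have $b\le\lambda\delta$ everywhere, and $b\le0$ if $t=-2\delta$ or $\sigma\ge3/4$. If the claim fails, \eqref{above} shows that $u+\varphi-b$ attains a negative minimum at a point $(\bar t,\bar\sigma,\bar x)$ with $\bar t>-2\delta$, $\bar\sigma<3/4$, and $\bar x\in D$. Up to a constant, the function $(b-\varphi)(\cdot,\bar\sigma,\cdot)$ then touches $u$ from below at $(\bar t,\bar x)$.

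Let the radius in the viscosity inequality tend to zero. By monotone convergence, as in \cite[Lemma 3.3]{CS}, the second differences of $u(\bar t,\cdot)$ at $\bar x$ are integrable against $K_s$, and
\begin{equation}\label{up}
M_0^-u(\bar t,\bar x)\le\partial_t(b-\varphi)+\eps_0\le2\lambda\bar\Phi-\lambda\delta(C_1+2)+\|\partial_t\varphi\|_\infty+\eps_0,
\end{equation}
where $\bar\Phi=\Phi[g(\bar t,\cdot)](\bar\sigma,\bar x)$.

Now freeze $t=\bar t$, and let $G=u+\varphi-b-\min(u+\varphi-b)$. Then $G\ge0$ and $G\ge g-\lambda\delta$. For all $\tau$ and $z$,
\[
u(\bar x+z)-u(\bar x)=G(\bar\sigma+\tau,\bar x+z)+(b-\varphi)(\bar\sigma+\tau,\bar x+z)-(b-\varphi)(\bar\sigma,\bar x).
\]
We integrate against $a(z)\gamma_\tau(dz)\nu(d\tau)$, with $a\in\A^0_q$. In the term containing $G$ we keep only $\bar\sigma+\tau\in[1,2]$, where the density of $q\nu$ is at least $2\lambda$. This gives
\[
M_0^-u(\bar t,\bar x)\ge2\lambda(\bar\Phi-\lambda\delta)-\lambda\delta C_1-\sn{\varphi(\bar t,\cdot,\cdot)}.
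\]
Comparing with \eqref{up}, we get $\lambda\delta(2-2\lambda)\le2\eps_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{ell} and \ref{par}]
We write the argument in the parabolic case. In the elliptic case one drops the variable $t$, takes $\bar g=g$, and uses Lemma \ref{growth} in place of Lemma \ref{growthpar}. All constants then depend only on $q$ and $s_0$.

\textbf{Step 1: Normalization.} Move the later of the two points to the origin, and take a small fixed multiple of $\varrho$ as the unit of length. The inequalities then hold in $(-1,0]\times B_{4\sqrt N}$. Multiply $u$ by a continuous cutoff that equals $1$ on $B_{3\sqrt N}$ and has compact support in $B_{4\sqrt N}$. By \eqref{tail}, this changes the right-hand sides in $O=B_{2\sqrt N}$ by at most $\|u\|_\infty/s$.

After dividing by a multiple of $\|u\|_\infty+\varrho^{2s}C_0$, we may thus assume that $u$ is continuous and compactly supported in $x$, that $|u|\le1/2$, and that both inequalities hold in $(-1,0]\times O$ with $C_0=1$.

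Let $D=\overline B_{\sqrt N}$ and $\varphi_0(x)=\Theta_0(|x|^2/N)$. Here $\Theta_0$ is smooth and nondecreasing, vanishes on $(-\infty,1/4]$, and equals $1$ on $[1,\infty)$. The second differences of $\varphi_0$ are bounded by $C\min\{|z|^2/N,1\}$, so $\|\varphi_0\|_*\le C$.

\textbf{Step 2: Induction.} Let $d_k=(1-c_0)^k$ and $r_k=\theta^{k+1}$, where $\theta\in(0,1/4)$ is to be chosen. We construct nested intervals $[m_k,m_k+d_k]\subset[-1/2,1/2]$ and smooth functions $\psi_k(t,\sigma,x)\in[0,1]$ such that
\begin{gather}
m_k-\varphi_k\le u\le m_k+d_k+\varphi_k\ \text{ everywhere},\qquad\varphi_k=\varphi_0+c_0\sum_{i<k}d_i\psi_i,\label{ind1}\\
\|\psi_k\|_*\le Cr_k^{-s},\qquad\psi_k(t,0,x)=0\ \text{ if }|x|\le\tfrac18\sqrt{r_k}\text{ and }|t|\le\tfrac\delta2r_k^s .\label{ind2}
\end{gather}
We start with $m_0=-1/2$. Suppose that \eqref{ind1} holds for $k$ and \eqref{ind2} for all smaller indices. Since $c_0\le1/2$,
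\begin{equation}\label{small}
\frac{r_k^s}{d_k}\big(1+\|\varphi_k\|_*\big)\le C\sum_{j\ge1}(2\theta^s)^j\le\eps_0,
\end{equation}
provided that $\theta$ is small, independently of $k$.

Let $g=\min\{1,(u-m_k)^+/d_k\}$. By \eqref{ind1},
\[
\frac{u-m_k+\varphi_k}{d_k}\ge g,\qquad\frac{m_k+d_k-u+\varphi_k}{d_k}\ge1-g .
\]
Both left-hand sides are at least $1$ for $x\notin D$, because $\varphi_0=1$ there.

We pass to the variables $(t/r_k^s,\sigma/r_k,x/\sqrt{r_k})$. One of the numbers $\Phi[\bar g](0,0)$ and $\Phi[1-\bar g](0,0)$ is at least $1/2$. We assume that it is the first, the other case being symmetric. By \eqref{small}, the growth lemma applies to $(u-m_k)/d_k$ and $\varphi_k/d_k$. It gives
\begin{equation}\label{gain}
u+\varphi_k\ge m_k+c_0d_k\qquad\text{where }t\ge-\delta,\ \ \sigma\le\tfrac12,\ \ \Phi[\bar g]\ge\tfrac14 .
\end{equation}
In the same variables, define
\[
\psi_k=1-\chi_0(t)\,\chi_1(\sigma)\,\Theta_1(\Phi[\bar g]),
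\]
with fixed smooth cutoffs taking values in $[0,1]$ and such that
\begin{itemize}
\item $\chi_0=1$ on $[-\delta/2,0]$ and $\chi_0=0$ on $(-\infty,-\delta]$;
\item $\chi_1(0)=1$ and $\chi_1=0$ on $[1/2,\infty)$;
\item $\Theta_1=0$ on $[0,1/4]$ and $\Theta_1=1$ on $[3/8,1]$.
\end{itemize}
Inequality \eqref{gain} holds wherever $\psi_k<1$. Hence \eqref{ind1} holds for $k+1$, with $m_{k+1}=m_k+c_0d_k$. After scaling back, the first part of \eqref{ind2} follows from Lemma \ref{barrier}. The second part follows from $\Phi[\bar g](0,0)\ge1/2$ and $|\nabla\Phi[\bar g](0,\cdot)|\le1$, see \eqref{pars}.

\textbf{Step 3: Conclusion.} If $|x|\le\sqrt{r_k}/8$ and $|t|\le\delta r_k^s/2$, then $\varphi_{k+1}(t,0,x)=0$. Evaluating \eqref{ind1} at $\sigma=0$, we get $|u(t,x)-u(0,0)|\le d_{k+1}$. This is the required estimate, with $\alpha$ defined by $\theta^{\alpha/2}=1-c_0$.
\end{proof}

\section{Consequences and the second-order case}

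\begin{proof}[Proof of Corollary \ref{domain}]
Extend $u$ by zero. Fix $x$, let $R=d(x)/2$, and let $y\in B_R(x)$, so that $d(y)\ge R$. By \eqref{sigma}, the kernels of $-\kappa_{N,s}\mathcal L_s(\Omega(y),\cdot)$ and of $L_a$, with $a=\one_{\Sigma(y)}$, agree for $|z|<\zeta R$. By \eqref{tail}, on test functions $\varphi_r$ with $r<\zeta R$ the two operators differ by at most $2s^{-1}(N/(\zeta R)^2)^s\|u\|_\infty$. Hence $u$ satisfies the inequalities of Theorem \ref{ell} in $B_R(x)$, with
\[
C_0=\sup_{B_R(x)}|f|+C(s_0,\zeta,\Lambda)\,(N/R^2)^s\|u\|_\infty .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{isaacs}]
Let $\mathcal I=\inf_i\sup_jL_{a_{ij}}$. We use \cite[Theorem 5.9]{CS}: if $u_1,u_2$ are bounded, $f_1,f_2$ are continuous, and $\mathcal Iu_1\ge f_1$, $\mathcal Iu_2\le f_2$ in the viscosity sense, then $M^+(u_1-u_2)\ge f_1-f_2$. For a unit vector $e$ and $\delta>0$, the function $w=(u(\cdot+\delta e)-u)/\delta$ therefore satisfies
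\[
w-M^+w\le\operatorname{Lip}(f),\qquad w-M^-w\ge-\operatorname{Lip}(f).
\]
Testing at a maximum of $\pm w-\eps(1+|x|^2)^{s/2}$ and letting $\eps\to0$, we get $|w|\le\operatorname{Lip}(f)$. Theorem \ref{ell}, applied in all balls of radius $2\sqrt N$, gives
\[
|w(x)-w(y)|\le C\operatorname{Lip}(f)|x-y|^\alpha\qquad\text{for all }x,y\in\R^N .
\]
Letting $\delta\to0$, we find that $\partial_eu$ is continuous and obeys the same bound. We conclude by taking the supremum over $e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Write $x=(x',x'')\in\R^{N/2}\times\R^{N/2}$, and let $Jx=(x',-x'')$ and $y(x)=Jx\cdot x/|x|^2$. The first Dirichlet eigenfunction of the spherical domain $\{y>-\eps\}$, with eigenvalue $\lambda_1$, extends to a positive harmonic function $v$ on the corresponding cone. This function depends only on $(|x'|,|x''|)$ and is homogeneous of degree $\alpha_N>0$, where $\alpha_N(\alpha_N+N-2)=\lambda_1$.

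On the sphere, $y$ is $2$-Lipschitz and has median $0$. By L\'evy's concentration inequality, the set $\{y<-\eps/2\}$ has normalized measure at most $e^{-\eps^2(N-2)/32}$. The test function $\min\{1,2(y+\eps)^+/\eps\}$ then gives
\[
\alpha_N\le\frac{\lambda_1}{N-2}\le\frac{32}{\eps^2(N-2)}\,e^{-\eps^2(N-2)/32}\le e^{-\eps^2(N-2)/32}<1 .
\]

The map $(\Id+\eps J)^{-1/2}$ sends $\{|x'|>|x''|\}$ onto $\{y>-\eps\}$. Define $u(x)=v((\Id+\eps J)^{-1/2}x)$ for $|x'|\ge|x''|$, and $u(x',x'')=-u(x'',x')$ elsewhere. As a function of $(|x'|,|x''|)$, this is an odd reflection across the diagonal. Hence $u\in C^{1,1}_{\rm loc}(\R^N\setminus\{0\})$, and $(\Id\pm\eps J):D^2u=0$ on the two sides of the cone. The Pucci inequalities follow away from the origin. At the origin no $C^2$ function touches $u$, because $u$ changes sign and is homogeneous of degree less than one.
\end{proof}

\begin{thebibliography}{99}
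\bibitem{BG} R.~F. Bass, M. Gordina, Harnack inequalities in infinite dimensions, \emph{J. Funct. Anal.} 263 (2012).
\bibitem{BL} R.~F. Bass, D.~A. Levin, Harnack inequalities for jump processes, \emph{Potential Anal.} 17 (2002).
\bibitem{BCF} C. Bjorland, L. Caffarelli, A. Figalli, Non-local gradient dependent operators, \emph{Adv. Math.} 230 (2012).
\bibitem{BS} S. Buccheri, U. Stefanelli, Viscosity solutions for nonlocal equations with space-dependent operators, arXiv preprint (2022).
\bibitem{CS} L. Caffarelli, L. Silvestre, Regularity theory for fully nonlinear integro-differential equations, \emph{Comm. Pure Appl. Math.} 62 (2009).
\bibitem{CD} H. Chang Lara, G. D\'avila, Regularity for solutions of non local parabolic equations, \emph{Calc. Var. Partial Differential Equations} 49 (2014).
\bibitem{EMZ} R. Eldan, D. Mikulincer, A. Zhai, The CLT in high dimensions: quantitative bounds via martingale embedding, \emph{Ann. Probab.} 48 (2020).
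\bibitem{G} L. Gross, Logarithmic Sobolev inequalities, \emph{Amer. J. Math.} 97 (1975).
\bibitem{H} M. Hairer, Exponential mixing properties of stochastic PDEs through asymptotic coupling, \emph{Probab. Theory Related Fields} 124 (2002).
\bibitem{HZ} Z. Hao, X. Zhang, Harnack estimates for nondivergence kinetic equations, arXiv:2609.15534.
\bibitem{JX} Y. Jiang, L. Xu, A counterexample to integral Aleksandrov--Bakelman--Pucci estimates for a nonlocal operator, arXiv:2610.16162.
\bibitem{KRS} M. Kassmann, M. Rang, R.~W. Schwab, Integro-differential equations with nonlinear directional dependence, \emph{Indiana Univ. Math. J.} 63 (2014).
\bibitem{KS} N.~V. Krylov, M.~V. Safonov, A property of the solutions of parabolic equations with measurable coefficients, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 44 (1980).
\bibitem{LM} A. Loher, C. Mooney, C. Mouhot, L. Niebel, L. Silvestre, Y. Zhu, An Aleksandrov estimate for kinetic equations with rough coefficients, arXiv:2610.13921.
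\bibitem{Mou} C. Mou, Perron's method for nonlocal fully nonlinear equations, \emph{Anal. PDE} 10 (2017).
\bibitem{NT} T.~M. Nascimento, E.~V. Teixeira, New regularity estimates for fully nonlinear elliptic equations, arXiv:2204.06034.
\bibitem{Sa} M.~V. Safonov, Unimprovability of estimates of H\"older constants for solutions of linear elliptic equations with measurable coefficients, \emph{Mat. Sb.} 132 (1987).
\bibitem{SS} R.~W. Schwab, L. Silvestre, Regularity for parabolic integro-differential equations with very irregular kernels, \emph{Anal. PDE} 9 (2016).
\bibitem{S1} L. Silvestre, H\"older estimates for solutions of integro-differential equations like the fractional Laplace, \emph{Indiana Univ. Math. J.} 55 (2006).
\bibitem{S2} L. Silvestre, On the differentiability of the solution to the Hamilton--Jacobi equation with critical fractional diffusion, \emph{Adv. Math.} 226 (2011).
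\bibitem{T} M. Talagrand, Transportation cost for Gaussian and other product measures, \emph{Geom. Funct. Anal.} 6 (1996).
\end{thebibliography}

\end{document}
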